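# Syzygy bundles of general branched covers are balanced

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bujokas and Patel that all syzygy bundles of a general degree $d$ cover of $\mathbb P^1$ are balanced when the genus is large, with an explicit bound. More generally, we attach a principal bundle to a Galois cover of any curve, and show that a general cover with many branch points gives a general principal bundle. Over a base of genus at least two, this proves stability of all Casnati–Ekedahl bundles in large genus. We also give a counterexample to the genus one case of Beauville's conjecture on direct images.

## 1. Introduction

We work over $\mathbb C$. Let $\pi:X\to Y$ be a simply branched cover of smooth projective curves, of degree $d\ge4$, with $b$ branch points. Let $g$ and $h$ be the genera of $X$ and $Y$, and let $E=(\pi_*\mathcal O_X/\mathcal O_Y)^\vee$ be the Tschirnhausen bundle. The relative minimal resolution of $X\subset\mathbb PE$ is built from *syzygy bundles* $N_1,\dots,N_{d-2}$ on $Y$, the last of which is a line bundle [CE]. A bundle $\bigoplus\mathcal O(e_j)$ on $\mathbb P^1$ is *balanced* if all $|e_j-e_k|\le1$.

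**Conjecture** (Bujokas–Patel [BP1, Conjecture A]). *If $Y=\mathbb P^1$ and $g\gg d$, then all syzygy bundles of a general cover are balanced.*

For a Galois cover $f:C\to Y$ with group $\Gamma$ and a representation $W$, put $E_W=(f_*\mathcal O_C\otimes W)^\Gamma$. For the Galois closure of $\pi$ and the Specht module $V_\lambda$ of $S_d$, write $E_\lambda$. Castryck, Vermeulen and Zhao [CVZ, Theorem 3] proved that on $\mathbb P^1$
$$N_i\cong E_{\lambda_i}^\vee,\qquad \lambda_i=(d-i-1,2,1^{i-1}),\quad 1\le i\le d-3.\tag{1}$$
They asked for which $d,g,\lambda$ the general $E_\lambda$ is balanced [CVZ, Problem 6]. For $h\ge1$, Bujokas and Patel asked whether the $N_i$ of a general cover are stable [BP2, Question 4.1].

### Previous results

* On $\mathbb P^1$, the general $E$ is balanced [Ba]. The conjecture was known for $N_1$ (and dually $N_{d-3}$) when $g\ge(d-1)(d-3)$, and for all $N_i$ when $g\equiv1\pmod d$ [BP1]. This settles it only for $d\le5$. Some lower bound on $g$ is necessary [BH, BP1].
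* Landesman and Litt [LL] proved that on $\mathbb P^1$ *consecutive* summands of the general $E_\lambda$ differ in degree by at most one. On a general pointed curve of genus $h$, they obtained semistability for irreducible representations of dimension less than $2\sqrt{h+1}$.
* For $h\ge2$, the Tschirnhausen bundle of a general primitive cover is stable [CLV2], and it is a general bundle when $g$ is large [DP].

### New results

**Theorem 1.** *Let $\lambda$ be a partition of $d$ that is not a hook. If $2g+2d-2\ge(\dim V_\lambda)^4$, then $E_\lambda$ is balanced for a general cover of $\mathbb P^1$ of degree $d$ and genus $g$. In particular $N_i$ is balanced once $2g+2d-2\ge(\operatorname{rk}N_i)^4$, so the Bujokas–Patel conjecture holds.*

For the hook $\lambda=(d-i,1^i)$ one has $E_\lambda^\vee=\bigwedge^iE$ [CVZ, Proposition 2]. This is generically balanced exactly when $\min(i,d-1-i,e,d-1-e)\le1$, where $e$ is the remainder of $g$ modulo $d-1$. Thus the problem of [CVZ] is solved in large genus and characteristic zero.

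Now let $\Gamma$ be any finite group, $c\subset\Gamma\smallsetminus\{1\}$ a union of conjugacy classes generating $\Gamma$, and $V$ a representation. In §2 we define a semisimple group $G$ from these data, and a principal $G$-bundle $\mathcal P$ for each $\Gamma$-cover with local monodromies in $c$. It induces $\mathbb PE_W$ for every irreducible $W\subset V$. Let $b_\kappa$ be the number of branch points with monodromy in the class $\kappa\subset c$.

**Theorem 2.** *There is a constant $b_0=b_0(\Gamma,c,V)$ with the following property. Let $Y$ be any smooth projective curve of genus $h$. Let $H$ be any component of the Hurwitz space of connected such covers of $Y$, with $b_\kappa\ge b_0(h+1)$ for all $\kappa\subset c$. Then $H\to\operatorname{Bun}_G(Y)$ is generically smooth, and so dominates a connected component.*

**Corollary 3.** *Let $h\ge2$ (respectively $h=1$), and let $b_0$ be large in terms of $\Gamma$.*

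1. *For a general cover in $H$, the bundle $E_W$ is stable (respectively semistable) for every irreducible representation $W$ of $\Gamma$.*
2. *For a general simply branched cover with group $S_d$ and $b\ge b_0(h+1)$, every $N_i$ is stable (respectively semistable). Moreover $(\mathbb PE,\mathbb PN_1,\dots,\mathbb PN_{\lfloor(d-3)/2\rfloor})$ is a general tuple of projective bundles of its ranks and degrees.*

These statements concern general covers. Beauville [Be] conjectured that for *every* finite map of curves, the direct image of a general bundle is stable if $h\ge2$ and semistable if $h=1$. This holds for general covers [CLV3] and is listed as open in [CLV4]. A short independent argument in §7 disproves the case $h=1$. We do not decide the case $h\ge2$.

**Proposition 4.** *There is a degree $10$ map $\pi$ from a genus $2$ curve to an elliptic curve such that $\pi_*L$ is unstable for every line bundle $L$ of degree $4$.*

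### Method

The starting idea comes from Coskun, Larson and Vogt's work on normal bundles of space curves [CLV1, §§4, 8]. They attach rational curves on which the bundle is perfectly balanced, arrange that the resulting modifications amount to a twist, and exploit the canonical identification of fibres along such curves.

We attach perfectly balanced tails to a cover. A tail leaves the limit of $\mathcal P$ unchanged, but its trivialization carries new deformation directions to the point of attachment. These directions span a Lie algebra, which turns out to be all of $\operatorname{Lie}G$ (§3). Together with an example from [BP1] and Marin's theorem [Ma], this already proves the conjecture. Section 4 supplies perfectly balanced tails for every group, as well as the explicit bound.

Killing cohomology with many tails is also the strategy of [DP]. Differentiating a Harder–Narasimhan filtration along an isomonodromic family, as in §4, follows [BHH, LL].

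## 2. The principal bundle of a cover

In §§2–5 a *cover* is a possibly disconnected $\Gamma$-cover $C\to Y$ with local monodromies in $c$. At a ramification point with monodromy $\gamma$ of order $n_\gamma$, we use a coordinate $t^{1/n_\gamma}$, where $t$ is a coordinate on $Y$ and $\gamma$ acts by rotation through $2\pi/n_\gamma$.

Give $V$ an invariant Hermitian form. For $\gamma\in c$, let $A_\gamma$ be the self-adjoint operator with eigenvalues in $[0,1)$ such that $e^{2\pi iA_\gamma}=\gamma$ on $V$. The Lie algebra generated by the $A_\gamma$ is closed under adjoints, so it is the sum of its centre and a semisimple algebra $\mathfrak g$. Let $a_\gamma\in\mathfrak g$ be the component of $A_\gamma$. Let $G$ be the adjoint group of $\mathfrak g$, and put $m=\dim\mathfrak g$. We may assume $m>0$.

Conjugation gives a homomorphism $\rho:\Gamma\to G$ with $\rho(\gamma)=\exp(2\pi ia_\gamma)$. We use the following properties.

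* The $a_\gamma$ generate $\mathfrak g$, and $n_\gamma a_\gamma$ is a cocharacter of $G$.
* The operator $\operatorname{ad}a_\gamma$ is self-adjoint for $\operatorname{tr}(xy^*)$, with eigenvalues in $(-1,1)\cap\frac1{n_\gamma}\mathbb Z$.
* $\mathfrak g^\Gamma=0$. Indeed, $A_\gamma$ is a polynomial in $\gamma$, so an invariant element is central.

Define $\mathcal P$ as follows. Its local sections are the $\Gamma$-equivariant holomorphic maps $\Phi$ from $C$, minus its ramification points, to $G$, such that $t^{-a_\gamma}\Phi$ extends holomorphically over each ramification point. The group $G$ acts on the right. This is independent of the choice of $t$, and it is algebraic in families.

Sections of $E_W$ are equivariant maps $C\to W$, and $t^{A_\gamma}$ is a local frame. If $W\subset V$ is irreducible under $\Gamma$, it is irreducible under $\mathfrak g$, and $A_\gamma-a_\gamma$ acts on it by a scalar. So $\mathbb PE_W$ is induced from $\mathcal P$ by $G\to\operatorname{PGL}(W)$.

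Let $\mathcal G=\operatorname{ad}\mathcal P$. Its sections are the equivariant $\mathfrak g$-valued functions $\sigma$ with $\operatorname{Ad}(t^{-a_\gamma})\sigma$ holomorphic. The Killing form makes $\mathcal G$ self-dual. Differentiation defines a flat logarithmic connection $\nabla$ on $\mathcal G$, also in families. Near a branch point $p_i$, the constants $a_\gamma$ define a flat local section $R_i$, and the residue of $\nabla$ is $\operatorname{ad}R_i$.

Call a cover *versal* if moving its branch points gives a surjective Kodaira–Spencer map $\mathbb C^b\to H^1(Y,\mathcal G)$. This condition is open. It says that the map to the smooth stack $\operatorname{Bun}_G(Y)$ is smooth at the cover.

**Lemma 2.1.** *A cover is versal if and only if no nonzero $\varphi\in H^0(\mathcal G\otimes\omega_Y)$ satisfies $\langle\varphi,R_i\rangle(p_i)=0$ for all $i$.*

*Proof.* Moving $p_i$ by $\varepsilon$ changes the clutching function on a circle around $p_i$ by $(1-\varepsilon/(t-p_i))^{a_\gamma}$. So the Kodaira–Spencer class is represented, up to sign, by the principal part $R_i/(t-p_i)$. Apply Serre duality. ∎

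By Grothendieck [Gr], a $G$-bundle on $\mathbb P^1$ is given by a cocharacter $\mu$. Call it *rigid* if $H^1(\mathcal G)=0$, that is, if $|\langle\alpha,\mu\rangle|\le1$ for every root $\alpha$. Each class in
$$\pi_1(G)=\{\text{cocharacters}\}/\{\text{coroot lattice}\}$$
contains exactly one such $\mu$ up to the Weyl group, namely its minuscule or zero representative. So a rigid bundle is determined by its topological type.

A *block* is a sequence $(\gamma,\dots,\gamma)$ of length $n_\gamma$.

**Lemma 2.2.** *If the monodromy sequence of a cover of $\mathbb P^1$ consists of blocks for $\gamma_1,\dots,\gamma_k$, then $\mathcal P$ has class $\pm\sum_j[n_{\gamma_j}a_{\gamma_j}]\in\pi_1(G)$, the sign being a convention.*

*Proof.* Enclose the blocks in disjoint discs, outside which the cover is trivial. Over one disc the cover is induced from $y^n=\prod_{i=1}^n(t-p_i)$, and $\mathcal P$ is trivialized by $y^{na_\gamma}$. On the boundary circle $y$ has winding number one. ∎

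## 3. Tails

A *tail* is a cover $T$ of $\mathbb P^1$, with coordinate $z$, that is unbranched over $\infty$ and has a marked point over $\infty$. It is *rigid* if $\mathcal P_T$ is rigid, and *perfect* if $\mathcal P_T$ is trivial.

By Grothendieck's theorem, $\mathcal P_T$ has a section $\Phi$ over $\mathbb A^1$ which on the marked sheet near $\infty$ has the form
$$\Phi(z)=\psi(z)z^\mu,$$
with $\psi$ a $G$-valued function holomorphic at $\infty$. For a perfect tail we take $\mu=0$ and $\psi(\infty)=1$, which determines $\Phi$. Then
$$\Phi^{-1}d\Phi=\sum_i r_i\frac{dz}{z-z_i},$$
where the $z_i$ are the branch points and $r_i\in\mathfrak g$ is the value of $R_i$ at $z_i$ in the frame $\Phi$. We call the $r_i$ the *residues* of $T$.

Let $C_0\to Y$ be a cover. Choose a disc $|t|<1$ centred at $q\in Y$ and containing no branch point, and choose a sheet above it. For small $\varepsilon\ne0$, replace $C_0$ over the disc by the pullback of $T$ under $z=t/\varepsilon$, matching the chosen sheet with the marked one. We say that the resulting cover $C_\varepsilon$ is obtained by *inserting* $T$ at $q$. Several tails may be inserted at distinct points at once.

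**Lemma 3.1.** *The bundles $\mathcal P_{C_\varepsilon}$ extend to a holomorphic family across $\varepsilon=0$. The limit $\mathcal P'$ agrees with $\mathcal P_{C_0}$ away from $q$.*

1. *If $T$ is rigid, then $\operatorname{ad}\mathcal P'\subset\mathcal G_{C_0}(q)$.*
2. *If $T$ is perfect, then $\mathcal P'=\mathcal P_{C_0}$. In a frame of the family over the disc, the vector $R_i$ at the new branch point $\varepsilon z_i$ equals $r_i$ for all $\varepsilon\neq0$.*

*Proof.* Trivialize over the disc by $\Phi(t/\varepsilon)\varepsilon^\mu$. On $\frac12<|t|<1$ this equals $\psi(t/\varepsilon)t^\mu$, which is holomorphic at $\varepsilon=0$ with value $\psi(\infty)t^\mu$. In case (1), $\operatorname{Ad}(t^\mu)$ has at most a simple pole. In case (2), the limiting clutching function is $1$. ∎

**Lemma 3.2.** *Suppose there is a connected perfect tail in which every class of $c$ occurs. Then there is a perfect tail whose residues span $\mathfrak g$.*

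*Proof.* Insert perfect tails $T_1,\dots,T_k$ at distinct finite points of the marked sheet of the trivial cover of $\mathbb P^1$. The trivial bundle is rigid, so by Lemma 3.1 the result is a perfect tail for small $\varepsilon$. Its normalized frame depends holomorphically on $\varepsilon$. Hence its residues converge to those of $T_1,\dots,T_k$. It therefore suffices to show that the span $M$ of the residues of *all* perfect tails is $\mathfrak g$.

A perfect tail stays perfect when its branch points move slightly. In this family $\Phi^{-1}d\Phi=\sum r_i\,d\log(z-z_i)$, and flatness gives Schlesinger's equations
$$\frac{\partial r_i}{\partial z_j}=\frac{[r_j,r_i]}{z_i-z_j}\qquad(i\ne j).$$
So the bracket of two residues of one perfect tail lies in $M$. By the limit construction above, so does the bracket of residues of two different perfect tails. Thus $M$ is a Lie subalgebra.

Now take the connected tail of the hypothesis. The form $\Phi^{-1}d\Phi$ has values in $M$, and $\Phi=1$ at the marked point. So $\operatorname{Ad}\Phi$ preserves $M$, and $d\Phi\,\Phi^{-1}$ has values in $M$.

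Each $\gamma\in c$ is the monodromy at some ramification point. There $\Phi=u^{a_\gamma}k(u)$, with $u=z-z_i$ and $k$ holomorphic. Since the eigenvalues of $\operatorname{ad}a_\gamma$ exceed $-1$,
$$u\,\Phi'\Phi^{-1}=a_\gamma+u\operatorname{Ad}(u^{a_\gamma})(k'k^{-1})\longrightarrow a_\gamma\qquad(u\to0).$$
So $M$ contains every $a_\gamma$, and $M=\mathfrak g$. ∎

**Proposition 3.3.** *Let $T$ be a perfect tail whose residues span $\mathfrak g$. Let $C_0\to Y$ be any cover, with $b'$ branch points. Insert $\ell\ge2h+b'$ copies of $T$ and at most one further rigid tail. Then $C_\varepsilon$ is versal for small $\varepsilon\neq0$.*

*Proof.* Let the copies of $T$ be inserted at $q_1,\dots,q_\ell$, and the rigid tail, if any, at $q_0$. Suppose versality fails along a sequence $\varepsilon\to0$. Normalize the sections given by Lemma 2.1 and pass to a convergent subsequence. The limit is a nonzero $\varphi\in H^0(\operatorname{ad}\mathcal P'\otimes\omega_Y)$.

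By Lemma 3.1(2), $\langle\varphi(q_j),r_i\rangle=0$ for all $i$ and all $j\ge1$, so $\varphi(q_j)=0$. By Lemma 3.1(1), $\varphi$ is therefore a section of $\mathcal G_{C_0}\otimes\omega_Y(q_0-q_1-\dots-q_\ell)$.

Sections of $\mathcal G_{C_0}$ are $\mathfrak g$-valued meromorphic functions on $C_0$ of size $O(|t|^{-1})$ at ramification points. So the coordinates of $\varphi$ are sections of the pullback to $C_0$ of a line bundle of degree $2h-2+b'+1-\ell<0$. Hence $\varphi=0$, a contradiction. ∎

**Remark 3.4.** Take $\Gamma=S_d$ and $V=V_{\lambda_i}$. For $g\equiv1\pmod d$, the general $N_i$ is a twist of a trivial bundle [BP1]. Then $\mathcal G$, a summand of $\mathcal{E}nd(N_i)$, is trivial, and Lemma 3.2 gives a tail $T$. Apply Proposition 3.3 to one connected cover of $\mathbb P^1$ for each even residue of $b'$ modulo the number of branch points of $T$. This shows that the general $\mathcal P$ is rigid for all large $g$, which gives the conjecture by §6.

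## 4. Rigidity over the projective line

**Lemma 4.1.** *Let $\mathfrak h\subset\mathfrak g$ be a $\Gamma$-invariant subspace and $\mathcal H\subset\mathcal G$ the subbundle of $\mathfrak h$-valued sections. Then $\deg(\mathcal G/\mathcal H)=\sum_i e_i$, where a branch point with monodromy $\gamma$ contributes $e_i=0$ if $[a_\gamma,\mathfrak h]\subset\mathfrak h$, and $e_i\ge1/n_\gamma$ otherwise.*

*Proof.* We have $\deg\mathcal G=0$. By the residue theorem, the formula holds with $e_i$ the trace of $\operatorname{ad}a_\gamma$ on the fibre $\lim_{t\to0}\operatorname{Ad}(t^{-a_\gamma})\mathfrak h$ of $\mathcal H$. In particular $e_i\in\frac1{n_\gamma}\mathbb Z$.

Let $\Pi$ be the orthogonal projection onto $\mathfrak h$. Let $P_\tau$ be the projection onto the eigenspaces of $\operatorname{ad}a_\gamma$ with eigenvalue greater than $\tau$. The limit subspace meets the image of $P_\tau$ in dimension $\operatorname{rk}(P_\tau\Pi)=\operatorname{rk}(\Pi P_\tau\Pi)$. Since $\operatorname{ad}a_\gamma=-1+\int_{-1}^1P_\tau\,d\tau$, we get
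$$e_i-\operatorname{tr}(\Pi\operatorname{ad}a_\gamma)=\int_{-1}^1\bigl(\operatorname{rk}(\Pi P_\tau\Pi)-\operatorname{tr}(\Pi P_\tau\Pi)\bigr)\,d\tau.$$
The linear form $x\mapsto\operatorname{tr}(\Pi\operatorname{ad}x)$ is $\Gamma$-invariant, so it vanishes because $\mathfrak g^\Gamma=0$. The integrand is nonnegative. It vanishes exactly when $\Pi P_\tau\Pi$ is a projection, that is, when $\Pi$ and $P_\tau$ commute. The lemma follows. ∎

**Theorem 4.2.** *Suppose $b_\kappa\ge n_\kappa m^2/2$ for every class $\kappa\subset c$, where $n_\kappa$ is the order of its elements. Then $\mathcal P$ is rigid for a general connected cover of $\mathbb P^1$ in every component of the Hurwitz space.*

*Proof.* Let the branch points $p_1,\dots,p_b\in\mathbb A^1$ vary in a small polydisc $B$. On $Z=B\times\mathbb P^1$, put $D_i=\{t=p_i\}$ and $\mathcal T=T_Z(-\log\sum D_i)$. We freely replace $B$ by a neighbourhood of a general point. In particular we assume that $\mathcal G$ has constant splitting type on the fibres of $Z\to B$.

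Let $\mathcal F\subset\mathcal G$ be the subbundle formed by the summands of degree $\ge0$. By Grothendieck's theorem its fibres are parabolic subalgebras, all conjugate to some $\mathfrak p$. In a local frame of $\mathcal P$ with $\mathcal F=\mathfrak p\otimes\mathcal O$, write $\nabla_\xi=\xi+\operatorname{ad}\eta(\xi)$. Two such frames differ by a map to the parabolic subgroup. So $\eta$ modulo $\mathfrak p$ defines a global map
$$\theta:\mathcal T\to\mathcal G/\mathcal F.$$

*Step 1: the image of $\theta$.* The sheaf $\mathcal T$ is generated by the subsheaves $\mathcal O(-D_i)\,\partial_{p_i}$ and the global fields $v(t)\partial_t+\sum v(p_i)\partial_{p_i}$, for $v=1,t,t^2$. On a fibre, every summand of $\mathcal G/\mathcal F$ has degree $\le-1$. So the global fields map to zero, and each $\mathcal O(-p_i)$ maps by constants into the summands $\mathcal O(-1)$.

After shrinking $B$, the image $\mathcal A$ of $\theta$ is therefore a subbundle, and on each fibre it is a sum of copies of $\mathcal O(-1)$. It suffices to prove $\mathcal A=\mathcal G/\mathcal F$.

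*Step 2: a filtration.* Put $\mathcal K_{-1}=\mathcal G$, and let $\mathcal K_0\subset\mathcal G$ be the preimage of $\mathcal A$. For $j\ge0$, define coherent sheaves
$$\mathcal K_{j+1}=\{x\in\mathcal K_j:\nabla_\zeta x\in\mathcal K_j\text{ for all }\zeta\in\mathcal T\},\qquad\mathcal Q_j=\mathcal K_{j-1}/\mathcal K_j.$$

We claim that $\nabla_\xi$ preserves every $\mathcal K_j$ when $\xi\in\ker\theta$. The sheaf $\mathcal K_0$ is generated by $\mathfrak p$ and the sections $\eta(\zeta)$. Since $\eta(\xi)$ has values in $\mathfrak p$, the operator $\nabla_\xi$ preserves $\mathcal F$, and flatness gives
$$\nabla_\xi\,\eta(\zeta)=\zeta(\eta(\xi))+\eta([\xi,\zeta])\in\mathcal K_0.$$
The inductive step follows from $\nabla_\zeta\nabla_\xi x=\nabla_\xi\nabla_\zeta x+\nabla_{[\zeta,\xi]}x$.

By the claim, $x\mapsto\bigl(\theta(\zeta)\mapsto\nabla_\zeta x\bigr)$ defines $\mathcal O$-linear injections
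$$\psi_j:\mathcal Q_{j+1}\hookrightarrow\mathcal A^\vee\otimes\mathcal Q_j\qquad(j\ge0).$$
So every $\mathcal Q_j$ is torsion-free, and if one vanishes then all later ones do. The filtration stabilizes at a $\nabla$-stable subsheaf $\mathcal H$.

A torsion-free sheaf on $Z$ is locally free outside codimension two. After shrinking $B$, all $\mathcal Q_j$ are locally free, of ranks $m_j$, and the $\psi_j$ stay injective on fibres.

*Step 3: each branch point costs degree.* Fix a general fibre. Let $\nu$ be the number of $i$ with $R_i(p_i)\notin\mathcal H|_{p_i}$. We claim that at each such point some $\psi_j$ drops rank.

The residue of $\eta$ along $D_i$ is $R_i$, so $R_i|_{D_i}$ lies in $\mathcal K_0|_{D_i}$. Let $j\ge0$ be the largest index such that it lies in $\mathcal K_j|_{D_i}$. Choose a local section $x=R_i+(t-p_i)y$ of $\mathcal K_j$. As the fibre is general, $x$ has nonzero image in $\mathcal Q_{j+1}|_{p_i}$. But $\nabla R_i=0$, and logarithmic fields preserve the ideal of $D_i$. So every $\nabla_\zeta x$ vanishes on $D_i$, and $\psi_j(x)$ vanishes at $p_i$. This proves the claim.

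On the fibre, the summands of $\mathcal Q_0$ have degree $\le-1$. By the injections $\psi_j$, those of $\mathcal Q_j$ have degree $\le j-1$. The saturation of the image of $\psi_j$ thus has degree at most $jm_{j+1}$. This degree exceeds $\deg\mathcal Q_{j+1}$ by at least the number of points where $\psi_j$ drops rank. Summing,
$$\deg(\mathcal G/\mathcal H)+\nu\le\sum_{j\ge0}(j-1)m_j<m^2/2.\tag{2}$$
The last inequality holds because $\sum m_j\le m$ and the nonzero $m_j$ form an initial segment.

*Step 4: conclusion.* The cover is connected and $\mathcal H$ is $\nabla$-stable, so $\mathcal H$ comes from a $\Gamma$-invariant subspace $\mathfrak h$. Suppose $\mathfrak h\ne\mathfrak g$. Since the $a_\gamma$ generate $\mathfrak g$, there is a class $\kappa$ for which one of the following holds.

* $[a_\gamma,\mathfrak h]\not\subset\mathfrak h$ for $\gamma\in\kappa$. Then $\deg(\mathcal G/\mathcal H)\ge b_\kappa/n_\kappa$ by Lemma 4.1.
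* $[a_\gamma,\mathfrak h]\subset\mathfrak h$ but $a_\gamma\notin\mathfrak h$ for $\gamma\in\kappa$. Then $\mathcal H=\mathfrak h\otimes\mathcal O$ in the frame $t^{a_\gamma}$, so $\nu\ge b_\kappa$. Also $\deg(\mathcal G/\mathcal H)\ge0$ by Lemma 4.1.

Both contradict (2). Hence $\mathcal H=\mathcal G$, so $\mathcal K_0=\mathcal G$ and $\mathcal A=\mathcal G/\mathcal F$. ∎

**Corollary 4.3.** *There is a perfect tail whose residues span $\mathfrak g$.*

*Proof.* Choose an integer $L\ge m^2/2$ divisible by $|\pi_1(G)|$. Take a cover of $\mathbb P^1$ with $L$ blocks for each $\gamma\in c$. It is connected, and $\mathcal P$ is topologically trivial by Lemma 2.2. For general branch points $\mathcal P$ is rigid by Theorem 4.2, hence trivial. Apply Lemma 3.2. ∎

## 5. Arbitrary base curves

**Proof of Theorem 2.** Fix a tail $T$ as in Corollary 4.3, with monodromy sequence $w$, and put $\ell=2h+|\Gamma|$. By Proposition 3.3, it suffices to show that $H$ contains the covers obtained by inserting $\ell$ copies of $T$ and one rigid tail into some cover with fewer than $|\Gamma|$ branch points. We use the argument of Conway and Parker (see the appendix of [FV]).

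Move all branch points into a disc. The cover is described by its monodromies along the handles and a sequence in $c$, whose product $\sigma$ is determined by the handle monodromies. Hurwitz moves carry an entry to the left unchanged and conjugate the entries it passes. They preserve the subgroup generated by the sequence.

If some $\gamma$ occurs more than $n_\gamma$ times, bring $n_\gamma+1$ copies together. Deleting $n_\gamma$ of them leaves a connected cover, from which the original is recovered by inserting the tail given by a block. Repeat this as long as possible. We obtain a connected cover $C'$ with at least $b_\kappa/|\Gamma|-|\Gamma|$ blocks of each class $\kappa$ inserted. Since $C'$ is connected, each insertion can be dragged to any sheet. This replaces its block by any conjugate block.

Choose a word $u$ in $c$ of length less than $|\Gamma|$ with product $\sigma$. Let $(x_1,\dots,x_k)$ consist of $u$ followed by $\ell$ copies of $w$. The length $k$ is bounded linearly in $h$. So for $b_0$ large, we can arrange that the sequence begins with the blocks of $x_1,\dots,x_k$ and ends with one block for each $\gamma\in c$. Moving one entry from each of the first $k$ blocks to the front gives a sequence
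$$(u,w,\dots,w,v).$$
The word $v$ has product $1$, generates $\Gamma$, and has at least $b_\kappa-k$ entries in each class $\kappa$. For $b_0$ large, Theorem 4.2 shows that $v$ defines a rigid tail when its branch points are general. The handle monodromies together with $u$ define the required cover $C_0$. ∎

**Proof of Corollary 3(1).** Take $V$ to be the regular representation. The components of $\operatorname{Bun}_G(Y)$ are irreducible and indexed by $\pi_1(G)$, and (semi)stability is open. By Theorem 2, it suffices to find in each component one bundle whose associated $\mathbb P(W)$-bundles are (semi)stable.

Let $K$ be the simply connected compact form of $G$, and let $z\in Z(K)=\pi_1(G)$. Every element of $K$ is a commutator [Go], and some pair $x_1,y_1$ generates a dense subgroup [Ku]. For $h\ge2$, solve $[x_1,y_1][x_2,y_2]=z$ and send the other standard generators of $\pi_1(Y)$ to $1$. This gives a flat $G$-bundle of type $z$. The associated projective unitary representation on $W$ is irreducible, so its bundle is stable [NS]. For $h=1$, any solution of $[x,y]=z$ gives a projectively unitary, hence semistable, bundle. ∎

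## 6. The symmetric group

Let $\Gamma=S_d$, let $c$ be the class of transpositions, and let $U$ be the standard representation. Here $A_s=(1-s)/4$. Write $\lambda'$ for the transpose of $\lambda$ and $\delta(\lambda)$ for the length of its diagonal.

**Theorem** (Marin [Ma, Theorem A and §4]). *The derived algebra of the Lie subalgebra of $\mathbb C[S_d]$ generated by the transpositions is the product of the following factors, acting in the evident way:*

* *$\mathfrak{sl}(U)$;*
* *$\mathfrak{sl}(V_\lambda)$, for each pair $\{\lambda,\lambda'\}$ of non-hooks with $\lambda\ne\lambda'$;*
* *for each non-hook $\lambda=\lambda'$, the algebra $\mathfrak{so}(V_\lambda)$ if $(d-\delta(\lambda))/2$ is even, and $\mathfrak{sp}(V_\lambda)$ if it is odd.*

The orthogonal case needs care, because $\mathcal O(1)\oplus\mathcal O^{2n-2}\oplus\mathcal O(-1)$ is rigid as an orthogonal bundle but is not balanced. The next lemma will exclude it.

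**Lemma 6.1.** *If $\lambda=\lambda'$ is not a hook and $(d-\delta(\lambda))/2$ is even, then $4$ divides $\dim V_\lambda$.*

*Proof.* Let $w_k$ be the number of hook lengths of $\lambda$ divisible by $2^k$. It equals the number of rim hooks of length $2^k$ that can be successively removed from $\lambda$ [JK, §2.7]. By the hook formula,
$$v_2(\dim V_\lambda)=\sum_{k\ge1}\bigl(\lfloor d/2^k\rfloor-w_k\bigr),$$
and every term is nonnegative. Diagonal hooks have odd length and the other hooks come in pairs, so each $w_k$ is even. The $k$-th term therefore has the parity of the $k$-th binary digit of $d$.

Suppose the sum is at most $1$. As $d\ge4$, this forces $d=2^j+e$ with $j\ge2$ and $e\in\{0,1\}$, and $w_{j-1}=2$. So removing two rim hooks from $\lambda$ leaves $e$ boxes. A rim hook has at most one diagonal box, so $\delta(\lambda)\le2+e$. Also $\delta(\lambda)\ge2$ and $\delta(\lambda)\equiv d\pmod2$, so $\delta(\lambda)=2+e$. Then $(d-\delta(\lambda))/2=2^{j-1}-1$ is odd, a contradiction. ∎

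**Proof of Theorem 1.** Take $V=V_\lambda$. Then $b=2g+2d-2\ge m^2$, so the general $\mathcal P$ is rigid by Theorem 4.2. Let $\mu$ be its cocharacter. The differences between degrees of summands of $E_\lambda$ are the differences between eigenvalues of $\mu$ on $V$.

If $\mathfrak g$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, every difference of distinct weights of $V$ is a root. So $E_\lambda$ is balanced.

Otherwise $\mathfrak g=\mathfrak{so}_{2n}$, with $n$ even by Lemma 6.1. The cocharacter $2a_s=-s/2$ is $(\frac12,\dots,\frac12)$ in suitable standard coordinates. It is minuscule, and its double $(1,\dots,1)$ lies in the coroot lattice because $n$ is even.

The Hurwitz space is irreducible by the Clebsch–Hurwitz theorem, and it contains covers with monodromy $(s_1,s_1,s_2,s_2,\dots)$. By Lemma 2.2, the class of $\mathcal P$ is $\frac b2[2a_s]$, which is $0$ or $[2a_s]$. So $\mu$ is conjugate to $0$ or to $2a_s$. In both cases $E_\lambda$ is balanced. The statement about $N_i$ follows from (1). ∎

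**Proof of Corollary 3(2).** We first extend (1) to any base curve. The linear part of the resolution gives subbundle inclusions $N_1\subset\operatorname{Sym}^2E$ and $N_i\subset N_{i-1}\otimes E$, hence $N_i\subset E^{\otimes(i+1)}$.

Away from the branch points, $E$ is the flat bundle attached to $U$. There $N_i$ is attached to the $i$-th syzygy space of the $d$ standard points in $\mathbb P(U)$. This space is a copy of $V_{\lambda_i}$ in $U^{\otimes(i+1)}$ (Wilson; see [CVZ, §1]).

Near a branch point with monodromy $s$, every representation $W$ of $S_d$ satisfies
$$E_W^\vee=(W^+\otimes\mathcal O)\oplus(W^-\otimes t^{-1/2}\mathcal O),$$
where $W^\pm$ are the eigenspaces of $s$ and we identify $W$ with its dual. So $E_{\lambda_i}^\vee\subset E^{\otimes(i+1)}$, and hence $E_{\lambda_i}^\vee\subset N_i$. The construction is local, so the colength is the same at every simple branch point of every degree $d$ cover. It is zero by (1) on $\mathbb P^1$.

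Thus $N_i\cong E_{\lambda_i}^\vee$, and part (1) gives (semi)stability. For the last assertion, take $V=U\oplus\bigoplus_{i\le(d-3)/2}V_{\lambda_i}$. Since $\lambda_i'=\lambda_{d-2-i}$, Marin's theorem gives $G=\operatorname{PGL}(U)\times\prod_i\operatorname{PGL}(V_{\lambda_i})$. Apply Theorem 2. ∎

## 7. Proof of Proposition 4

Let $X$ be the genus $2$ curve $y^2=x^5+x$, embedded as a theta divisor $\Theta$ in its Jacobian $J$. Put $\sigma(x,y)=(1/x,y/x^3)$, $\phi(x,y)=(-x,iy)$ and $\tau=\phi\sigma$. Then $\sigma$ and $\tau$ are involutions. They anticommute on $J$, because $\phi^2$ is the hyperelliptic involution.

Identify $\operatorname{NS}(J)$ with the Rosati-symmetric endomorphisms, so that $\Theta=1$. The class $n_0+n_1\sigma+n_2\tau$ has self-intersection $2(n_0^2-n_1^2-n_2^2)$. For $F=5+3\sigma+4\tau$ and $M=2+\sigma+\tau$ we get
$$F^2=0,\qquad F\cdot\Theta=10,\qquad M\cdot F=6,\qquad M^2=4,\qquad M\cdot\Theta=4.$$

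The class $F$ is primitive. Otherwise it would be divisible by $2$, and $(1+\sigma)/2$ would be a symmetric idempotent endomorphism, contradicting the irreducibility of $\Theta$. So $F$ is the class of an elliptic curve in $J$. Let $p$ be the quotient map by this curve. Then $\pi=p|_X$ has degree $10$.

Since $\operatorname{Pic}^0J\cong\operatorname{Pic}^0X$, every line bundle $L$ of degree $4$ on $X$ is the restriction of a line bundle $\mathcal M$ of class $M$. On the fibres of $p$, the bundles $\mathcal M$ and $\mathcal M(-\Theta)$ have degrees $6$ and $-4$. So $R^1p_*\mathcal M=0$, and $p_*\mathcal M\to\pi_*L$ is injective. The source has rank $6$ and degree $\chi(\mathcal M)=2$. The target has rank $10$ and degree $\chi(L)=3$. As $\frac26>\frac3{10}$, the bundle $\pi_*L$ is unstable. ∎
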